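\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\newcommand{\CO}{\mathcal O}\newcommand{\CF}{\mathcal F}\newcommand{\CG}{\mathcal G}
\newcommand{\CB}{\mathcal B}\newcommand{\CV}{\mathcal V}\newcommand{\CY}{\mathcal Y}
\newcommand{\CT}{\mathcal T}\newcommand{\SR}{\mathscr R}\newcommand{\SC}{\mathscr C}
\newcommand{\FX}{\mathfrak X}\newcommand{\FG}{\mathfrak G}\newcommand{\FN}{\mathfrak N}
\newcommand{\fg}{\mathfrak g}\newcommand{\BD}{\mathbb D}\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}\newcommand{\BR}{\mathbb R}\newcommand{\BA}{\mathbb A}
\newcommand{\BP}{\mathbb P}\newcommand{\Ga}{\mathbb G_a}\newcommand{\DD}{\mathbf D}
\newcommand{\se}{\mathsf e}\newcommand{\sh}{\mathsf h}\newcommand{\sff}{\mathsf f}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}\newcommand{\Kir}{\mathrm{Kir}}\newcommand{\CTe}{\mathrm{CT}}
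\newcommand{\la}{\mathrm{la}}\newcommand{\an}{\mathrm{an}}\newcommand{\dR}{\mathrm{dR}}
\newcommand{\sm}{\mathrm{sm}}\newcommand{\low}{\mathrm{low}}\newcommand{\high}{\mathrm{high}}
\newcommand{\RG}{R\Gamma}\newcommand{\hN}{\widehat N}\newcommand{\tX}{\widetilde{\FX}}
\newtheorem{thm}{Theorem}[section]\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}
\title{Supercuspidal locally $F$-analytic representations of $\GL_2(F)$\\ and $\CO_F$-analytic $(\varphi_q,\Gamma)$-modules of rank 2}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a finite extension of $\BQ_p$, with $p$ odd. Let $\Pi$ be an absolutely irreducible admissible locally $F$-analytic representation of $\GL_2(F)$, of canonical dimension one, whose Jacquet modules vanish. We show that $\Pi$ comes from an irreducible $\CO_F$-analytic Lubin--Tate $(\varphi_q,\Gamma)$-module of rank $2$. This module gives a Kirillov model of $\Pi$, and together with the central character it determines $\Pi$. We first show, with no hypothesis on Jacquet modules, that $\Pi$ has a resolution on the Bruhat--Tits tree. We then compute the rank by means of Hecke operators on the Fargues--Fontaine curve.
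\end{abstract}

\tableofcontents

\section*{Introduction}

This paper relates two theories attached to a finite extension $F$ of $\BQ_p$: that of Lubin--Tate $(\varphi_q,\Gamma)$-modules, and that of locally $F$-analytic representations of $G=\GL_2(F)$.

Let $\pi$ be a uniformizer of $\CO_F$, $q$ the order of the residue field, $L$ a finite extension of $F$, and $C=\mathbb C_p$. Let $\SR_L$ be the Robba ring, with the Lubin--Tate actions of $\varphi_q$ and $\Gamma=\CO_F^\times$. A $(\varphi_q,\Gamma)$-module over $\SR_L$ is {\it $\CO_F$-analytic} if the action of $\mathrm{Lie}\,\Gamma$ is $F$-linear. This action is then given by one operator $\nabla$. Let $B\supset P\supset N$ be the upper triangular, mirabolic and unipotent subgroups of $G$, so that $P=\left(\begin{smallmatrix}F^\times&F\\0&1\end{smallmatrix}\right)$. We use the basis
$$\se=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad \sh=\begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix},\qquad \sff=\begin{pmatrix}0&0\\1&0\end{pmatrix}$$
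of $\fg=\mathfrak{sl}_2$, and we also write $\nabla$ for $\mathrm{diag}(1,0)\in\mathfrak{gl}_2$.

For $F=\BQ_p$, Colmez \cite{Col10} used $(\varphi,\Gamma)$-modules to construct the $p$-adic local Langlands correspondence. That an absolutely irreducible admissible unitary Banach representation gives a module of rank at most $2$ is a theorem of Pa\v sk\=unas \cite{Pas} and of Colmez--Dospinescu--Pa\v sk\=unas \cite{CDP}. Both proofs rest on the mod $p$ representation theory of $\GL_2(\BQ_p)$. For general $F$, Fourquaux and Xie \cite{FX} classified the triangulable $\CO_F$-analytic modules of rank $2$, expecting them to correspond to representations of $G$, and Colmez \cite{Col16} attached representations to such modules.

We go in the opposite direction, from representations to $(\varphi_q,\Gamma)$-modules, and we treat the representations that are unrelated to principal series. We know of no earlier result of this kind for $F\neq\BQ_p$.

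All representations are locally $F$-analytic, on $L$-vector spaces of compact type, and irreducible means topologically irreducible. An absolutely irreducible admissible $\Pi$ has only scalar endomorphisms \cite{DS}. So it has a central character $\omega_\Pi$, and the Casimir element $\sh^2-\sh+\se\sff$ acts by a scalar $\lambda$. Equivalently $\se\sff=-P_\Pi(\nabla)$ for a monic quadratic polynomial $P_\Pi$. The canonical dimension of $\Pi$ (cf.\ \cite{ST2}) is then at most two. We use it in the following concrete form. It is {\it at most one} if the Banach completions of the dual $\Pi^*$ are torsion over the corresponding completions of $U(\fg)/(\sh^2-\sh+\se\sff-\lambda)$. It is {\it zero} if $\Pi$ is killed by an ideal of finite codimension of $U(\fg)$. We call $\Pi$ {\it supercuspidal} if its two Jacquet modules
$$H_0(N,\Pi)=(\Pi/\se\Pi)_N,\qquad H_1(N,\Pi)=(\Pi^{\se=0})_N$$
vanish. No Hausdorff quotient is taken here.

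Let $\FX$ be the variety of locally $F$-analytic characters of $\CO_F$ \cite{ST1}. Over $C$ it is the Lubin--Tate disc. The characters of $N$ form the space $\hN=\varprojlim_\pi\FX$, and the derivative of a character is a function $t$ on $\hN$. An $\CO_F$-analytic module $D$ defines an $F^\times$-equivariant vector bundle on $\hN\setminus0$ (Section \ref{ss:fourier}). Its {\it Kirillov module} is the representation
$$\Kir(D)=H^1_c(\hN\setminus0,D)$$
of $P$, on which $N$ acts through the universal character.

\begin{thm}\label{thm:main}
Suppose that $p$ is odd. Let $\Pi$ be an absolutely irreducible, admissible, supercuspidal representation of $G$ of dimension one. Then there is a unique $\CO_F$-analytic $(\varphi_q,\Gamma)$-module $D(\Pi)$ over $\SR_L$ with $\Pi|_P\cong\Kir(D(\Pi))$. Moreover:
\begin{enumerate}
\item $D(\Pi)$ has rank $2$, and it is not triangulable, even over $C$.
\item $P_\Pi(\nabla)$ kills $D(\Pi)/t$. There is a character $\tau$, independent of $\Pi$, such that $\det D(\Pi)[1/t]\cong\SR_L(\tau\omega_\Pi)[1/t]$.
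\item $\Pi$ is determined up to isomorphism by $D(\Pi)$ and $\omega_\Pi$.
\end{enumerate}
\end{thm}

By Kedlaya's theorem \cite{Ked}, an unramified twist of $D(\Pi)$ over a finite extension of $L$ is \'etale. So it comes from a $2$-dimensional overconvergent representation of $G_F$ \cite[Propositions 1.5, 1.6]{FX}. Theorem \ref{thm:main} also gives a multiplicity two statement: $H_1(N,\Pi\otimes\kappa)$ has dimension $2$ for every nontrivial locally $F$-analytic character $\kappa$ of $N$.

The proof has two independent parts. The first is an analytic form of the Schneider--Stuhler resolution \cite{SS}. For a vertex or an edge $\varsigma$ of the tree of $G$, let $\Pi_{\varsigma,n}$ be the space of analytic vectors of level $n$ at $\varsigma$ (Section \ref{ss:split}).

\begin{thm}\label{thm:res}
Suppose that $p$ is odd. Let $\Pi$ be absolutely irreducible and admissible, of dimension at most one. For all large $n$ the sequence
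$$0\to\bigoplus_{\text{edges }\varsigma}\Pi_{\varsigma,n}\to\bigoplus_{\text{vertices }v}\Pi_{v,n}\to\Pi\to0$$
is exact.
\end{thm}

Resolutions by compact inductions were known for principal series, by Kohlhaase--Schraen \cite{KS}, and for the cohomology of Drinfeld spaces, by Li--Su--Wu \cite{LSW}. Our proof separates $\Pi$ according to depth, as Moy and Prasad \cite{MP} do for smooth representations. The new difficulty is that depth could vary continuously along the support of $\Pi^*$. We exclude this by a convexity argument on an apartment.

Theorem \ref{thm:res} implies a finiteness property that we call {\it atomic} (Section \ref{ss:atomic}). The second part uses only this property, and it holds for all $p$.

\begin{thm}\label{thm:rank}
Let $\Pi$ be an atomic supercuspidal representation of $G$ with a central character. There is an $\CO_F$-analytic $(\varphi_q,\Gamma)$-module $D$ over $\SR_L$ with $\se^k\Pi\cong\Kir(D)$ for all large $k$. Over $C$, the module $D[1/t]$ is a direct sum of modules, each of which is a successive extension of one irreducible module of rank $2$.
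\end{thm}

To prove it we let the Hecke operators of Fargues--Scholze \cite{FS} act on locally analytic representations. For this we use the analytic de Rham stacks of Ansch\"utz, Bosco, Le Bras, Rodr\'iguez Camargo and Scholze \cite{ABLRS}; see \cite{ALRS} for closely related stacks. As in the construction of Drinfeld and Laumon \cite{Lau}, $D$ is a Whittaker coefficient of a Hecke transform of $\Pi$. Two Hecke operators give a module in two variables with a symmetry, whose antisymmetric part on the diagonal is governed by the central character. This forces rank $2$. The last step is modelled on the use of coalescing legs by V.~Lafforgue \cite{Laf}.

We do not prove that every non-triangulable module of rank $2$ is of the form $D(\Pi)$. Nor do we classify the representations with a nonzero Jacquet module, or those of dimension two.

The paper is organized as follows. Section \ref{sec:alg} studies completions of distribution algebras, and Section \ref{sec:tree} proves Theorem \ref{thm:res}. In Section \ref{sec:kir} we construct $D$ and compute morphisms. Hecke operators are introduced in Section \ref{sec:hecke}. Theorems \ref{thm:rank} and \ref{thm:main} are proved in Section \ref{sec:rank}.

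\section{Completions of distribution algebras}\label{sec:alg}

In Sections \ref{sec:alg} and \ref{sec:tree}, $p$ is odd. We work over a spherically complete, algebraically closed extension $K$ of $C$ with $|K^\times|=\BR_{>0}$ and residue field $k$, and we normalize $|\pi|=q^{-1}$. The {\it reduction} of a Banach space $V$ is $\bar V=V^{\le1}/V^{<1}$.

\subsection{Levels}

By \cite{ST1}, the distribution algebra of $\CO_F$ over $K$ is the ring of functions on the Lubin--Tate disc $\FX$, and $t$ is a period times the Lubin--Tate logarithm. Put $R_\ell=|p|^{1/(p-1)}q^\ell$. Let $\FX[\ell]$ be the closed disc around $0$ on which $t$ has norm $R_\ell$. Then $[\pi]^{-1}\FX[\ell]=\FX[\ell+1]$ for $\ell\ge-1$.

Rescale the coordinate of the special Lubin--Tate group to a coordinate $z$ for which $z=1$ is a $\pi$-torsion point. Then $\FX[0]=\{|z|\le1\}$. Its reduction is the additive $\mathbb F_q$-module, and $t$ reduces to $z-z^q$ up to a constant. On $\FX[\ell]$, the term in $z$ dominates $t$ if $\ell<0$, and the term in $z^q$ dominates if $0<\ell<1$.

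Let $H\subset\SL_2(F)$ be compact open and let $V$ be a Banach module over its distribution algebra $\mathscr D(H)$. We say that $Y\in\fg$ has {\it level $\le\ell$} on $V$ if the norms $\|Y^n\|/R_\ell^n$ are bounded and $\exp(sY)$ acts by the exponential series for $v_\pi(s)>\ell$. For an integer $a\le\ell+1$, this says that the action of $\mathscr D(\exp(\pi^a\CO_FY))$ extends to $\CO(\FX[\ell-a])$. So it is a bound on the coordinate $z$ of this subgroup. We call $z$ a {\it Fourier coordinate} of $Y$.

Let $\CT$ be the tree, and identify the standard apartment with $\BR$. For $\sigma\in\BR$ and large $r$, consider the condition
$$W(\sigma,r):\qquad \se,\ \sh,\ \sff\ \text{ have levels at most }\ r+\sigma,\ r,\ r-\sigma .$$
These bounds define a norm on $\fg$, and hence a completion $\widehat U_{\sigma,r}$ of $U(\fg)$. The condition says that $\widehat U_{\sigma,r}$ acts and that $G_{\sigma,r}=\exp\{Y:\|Y\|<R_0\}$ acts by exponentials. The norm depends only on $r$ and on the point of $\CT$. So $W(y,r)$ is defined for all $y\in\CT$, compatibly with the action of $G$. Computing in an apartment, we obtain:
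\begin{itemize}
\item[(W1)] $W(y,r)$ implies $W(y',r')$ if $r'\ge r+d(y,y')$.
\item[(W2)] If $y$ lies between $y_1$ and $y_2$, then $W(y_1,r+d(y_1,y))$ and $W(y_2,r)$ together imply $W(y,r)$.
\end{itemize}
Let $W$ be a conjunction of such conditions and $M$ a coadmissible $\mathscr D(H)$-module. We write $M_W$ for the universal Banach module over $K$ that receives $M$ and satisfies $W$, and we put $M_{y,r}=M_{W(y,r)}$. Here $H$ can be any group that fixes the points $y$ and contains the groups $G_{y,r}$ involved.

\subsection{The algebras $A_\BD$}

Let $H=\exp(\pi^{a_+}\CO_F\se)\exp(\pi^{a_0}\CO_F\sh)\exp(\pi^{a_-}\CO_F\sff)$. This product identifies $\mathscr D(H)$ with $\CO(\FX^3)$ as a space. Let $\BD$ range over the closed polydiscs in a fixed $\FX[m]^3$ whose radii exceed a fixed positive number.

\begin{lem}\label{lem:star}
Let $\epsilon>0$, and let $a_0$ and $a_++a_--a_0$ be large enough. Then convolution extends to $A_\BD=\CO(\BD)$, and $\|\mu*\nu-\mu\nu\|\le\epsilon\|\mu\|\|\nu\|$. If $a_+=a_0=a_-$, conjugation by an element of $\GL_2(\CO_F)$ on $A_{\FX[0]^3}$ is within $\epsilon$ of the substitution given by the adjoint action.
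\end{lem}
\begin{proof}
On $\CO_F^3$ the group law is $x+y+\beta(x,y)$. The terms of $\beta$ have degree $n\ge2$ and are divisible by $\pi^{(n-1)m'}$, where $m'$ tends to infinity with $\min(a_0,a_++a_--a_0)$. Multiplication of a distribution by $x_i$ is the derivation $\partial_i=d/dt_i$. Taylor's formula for a character in $\BD$ gives
$$\mu*\nu=\sum_{\alpha\in\mathbb N^3}\frac{t^\alpha}{\alpha!}\;\mathrm{mult}\big(\beta(\partial\otimes1,1\otimes\partial)^\alpha(\mu\otimes\nu)\big).$$
The operators $t_i$ and $\partial_i$ are bounded on $\CO(\BD)$, uniformly in $\BD$. So the terms with $\alpha\ne0$ are small when $m'$ is large. Conjugation is linear on $\CO_F^3$ up to an error of the same form as $\beta$, and the same argument applies.
\end{proof}

Thus $A_\BD$ has a multiplicative norm, and its reduction is a polynomial ring $k[e,h,f]$ in the three normalized Fourier coordinates. We put $M_\BD=A_\BD\otimes_{\mathscr D(H)}M$. The modules $M_{y,r}$ are of this form.

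Let $\epsilon<1$. Call a Banach algebra {\it $\epsilon$-affinoid} if it is a quotient Banach space of a Tate algebra and its product lifts to a bilinear map at distance $<\epsilon$ from the usual product.

\begin{lem}\label{lem:div}
If $A$ is $\epsilon$-affinoid, every submodule $I\subset A^a$ is finitely generated and closed.
\end{lem}
\begin{proof}
Replace $A$ by the Tate algebra with the lifted product, and $I$ by its preimage. Associativity will not be used. Choose $g_i\in I$ of norm $1$ whose reductions form a Gr\"obner basis of $\bar I$, for an order that refines the degree. Up to an error of norm at most some $\epsilon'<1$, each $g_i$ is a polynomial whose nonzero coefficients are units. Divide by these polynomials and iterate. This writes any $x$ as $\sum q_i*g_i+x'$, where $\|q_i\|\le\|x\|$ and $x'$ involves only standard monomials. If $x$ is in the closure of $I$, so is $x'$. A nonzero $x'$ would then give an element of $\bar I$ with a standard leading monomial. Hence $x'=0$.
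\end{proof}

A presentation $M_\BD=A_\BD^a/I$ gives a norm on $M_\BD$, with reduction $k[e,h,f]^a/\bar I$. Suppose that this reduction has dimension at most $1$, and let $\|g\|\le1$. For $\alpha$ outside finitely many residue classes, $\bar g-\bar\alpha$ is injective on $\bar M_\BD$, with cokernel of finite dimension. Then $g-\alpha$ is an isometry, and its cokernel has the same dimension. We denote this number by $\deg_{\bar g}M_\BD$. It is the degree of $\bar g$ on the $1$-cycle of $\bar M_\BD$, and it does not depend on the presentation.

From now on, presentations are induced from a polydisc with strictly larger radii. Fix a center of $\BD$. For $w\in\BZ^3$, let $\BD(\eta w)$ be the concentric polydisc whose radii are multiplied by $q^{\eta w_i}$. Let $\mathrm{in}_w$ denote the part of highest $w$-weight.

\begin{lem}\label{lem:special}
For small $\eta>0$ we have $\bar M_{\BD(\eta w)}=k[e,h,f]^a/\mathrm{in}_w\bar I$.
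\end{lem}
\begin{proof}
Let $A^\dagger\subset A_\BD$ be the ring of overconvergent elements, and $I^\dagger$ the module of relations over $A^\dagger$. The division of Lemma \ref{lem:div} preserves $A^\dagger$, because leading monomials remain dominant when all radii grow by the same small factor.

Add elements of $I^\dagger$ to the $g_i$, so that their reductions generate the Rees module of the $w$-filtration of $\bar I$. Then every syzygy of the $\mathrm{in}_w\bar g_i$ lifts to one of the $\bar g_i$, and by division to one of the $g_i$ over $A^\dagger$. For small $\eta$, an overconvergent $x$ of norm $1$ has reduction $\mathrm{in}_w\bar x$ on $\BD(\eta w)$, after rescaling. So on $\BD(\eta w)$ all syzygies of the reductions of the $g_i$ lift.

Write an element of the module of relations on $\BD(\eta w)$ as $\sum q_i*g_i$, and divide $(q_i)$ by the module of syzygies. The reduction of a nonzero remainder is not a syzygy. Hence the reduction of our element lies in the module generated by the $\mathrm{in}_w\bar g_i$.
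\end{proof}

\subsection{Localization}

Let $A=A_\BD$ be $\epsilon$-affinoid, and let $0<\alpha_0<1$ satisfy $\epsilon<\alpha_0^2$. Take $g\in A$ with $\|g\|\le1$, and an interval $I=[\alpha,\beta]\subset[0,1]$ with $\beta\ge\alpha_0$ and $\alpha\notin\,]0,\alpha_0[$. Let $\CO(I)$ be the ring of functions on $\alpha\le|Y|\le\beta$. For a finitely generated $A$-module $\FN$ put
$$\FN^I=\mathrm{coker}\big(Y-g:\CO(I)\widehat\otimes\FN\to\CO(I)\widehat\otimes\FN\big).$$

\begin{lem}\label{lem:loc}
The space $A^I$ is an $\epsilon\alpha_0^{-2}$-affinoid algebra, and $\FN^I$ is finitely generated over it. It is the universal Banach module that receives $\FN$ and on which $K[g]$ acts through $\CO(I)$. The functor $\FN\mapsto\FN^I$ is exact. If $I$ meets $I'$, the sequence
$$0\to\FN^{I\cup I'}\to\FN^I\oplus\FN^{I'}\to\FN^{I\cap I'}\to0$$
is exact. The construction can be repeated any number of times with other elements of $A$, with the same constant.
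\end{lem}
\begin{proof}
Let $A'$ be an algebra already obtained in this way. On $A'$ the derivation $\mathrm{ad}\,g$ has norm $<\epsilon/\alpha_0$. This is checked on $A$ and on the rescaled elements ${g'}^{\pm1}$ adjoined earlier. So the rule $Ya=aY+[g,a]$ makes $\CO(I)\widehat\otimes A'$ an $\epsilon\alpha_0^{-2}$-affinoid algebra in which $Z=Y-g$ is central. (This device comes from \cite{AW1}.)

By Lemma \ref{lem:div}, $Z$ has closed image on $\CO(I)\widehat\otimes\FN$, and the $Z$-power torsion is killed by a fixed power of $Z$. This torsion is stable under $d/dY$, and $[d/dY,Z]=1$. In characteristic $0$ it must therefore vanish. So $Z$ is injective, and the assertions follow from the corresponding ones for $\CO(I)\widehat\otimes\FN$.
\end{proof}

A {\it grid} is a finite set of elements $g$, each with finitely many division points in $[\alpha_0,1[$. A {\it cell} $Q$ chooses, for each $g$, a division point or a closed interval of the resulting subdivision of $[0,1]$. It defines a {\it piece} $\FN^Q$. By Lemma \ref{lem:loc}, the cubical \v Cech complex of the pieces is a resolution of $\FN$.

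\section{The resolution on the tree}\label{sec:tree}

Let $\Pi$ be as in Theorem \ref{thm:res}, and put $M=\Pi^*\widehat\otimes_LK$. The continuous $G$-endomorphisms of $M$ are scalars, as one sees by composing with continuous linear forms $K\to L$. Let $j$ be a large integer.

\subsection{The modules $M^\chi_\sigma$}

Fix $\ell\in\,]j-\frac12,j[$ and a nontrivial character $\chi$ of $\exp(\pi^j\CO_F\sh)/\exp(\pi^{j+1}\CO_F\sh)$. For $\sigma\in\BR$, extend $\chi$ to $G_{\sigma,\ell}$, trivially on the two root subgroups. Put
$$M^\chi_\sigma=\widehat U_{\sigma,\ell}\otimes_{\mathscr D(G_{\sigma,\ell})}(M\otimes\chi^{-1}).$$
By the Casimir relation, its reduction is supported on the cone $h^2+ef=0$. By the hypothesis on $\Pi$, the support has dimension at most $1$.

\begin{prop}\label{prop:tube}
For all $\sigma$ we have $\deg_hM^\chi_\sigma=0$.
\end{prop}
\begin{proof}
Put $\mu(\sigma)=\mathrm{vol}(G_{\sigma,\ell})\,(\deg_f-\deg_e)(M^\chi_\sigma)$. Conjugation by $\mathrm{diag}(\pi,1)$ shows that $\mu$ is periodic. We show that it is nondecreasing.

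Fix $\sigma_0$. For $\sigma$ near $\sigma_0$ we have $G_{\sigma_0,\ell}\subset G_{\sigma,\ell}$. The module $M'_\sigma=\widehat U_{\sigma,\ell}\otimes_{\mathscr D(G_{\sigma_0,\ell})}(M\otimes\chi^{-1})$ is a direct sum, indexed by the extensions of $\chi$ from the smaller group to the larger. The two groups differ only if one of $\ell\pm\sigma_0$ is an integer, say $\ell+\sigma_0$. The extensions are then permuted transitively by the elements $\exp(s\sff)$ with $v_\pi(s)\ge j-\ell-\sigma_0$. Since $\ell<j$, we have $\|\mathrm{ad}(s\sff)\|<1$. So these elements act trivially on the reduction of $\widehat U_{\sigma,\ell}$, and all summands have the same degrees. Thus
$$\mu(\sigma)=\mathrm{vol}(G_{\sigma_0,\ell})\,(\deg_f-\deg_e)(M'_\sigma).$$

The cone is normal, with class group of order $2$. So twice the $1$-cycle of the reduction of $M^\chi_{\sigma_0}$ is the divisor of a function $\sum_{n=n_-}^{n_+}a_n(h)u_n$. Here $a_{n_\pm}\ne0$, and $u_n=e^n$, $u_{-n}=f^n$ for $n\ge0$. On this divisor we have
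$$\deg_h=n_+-n_-,\qquad \deg_e=\max_nd_n,\qquad \deg_f=\max_n(d_n+2n),$$
where $d_n=\deg a_n+2\max(-n,0)$. So $(\deg_f-\deg_e)(M'_{\sigma_0})$ lies in $[n_-,n_+]$.

Apply Lemma \ref{lem:special} with $w=\pm(1,0,-1)$. Passing to $\mathrm{in}_w$ is a flat degeneration, so it specializes cycles. Just to the right and to the left of $\sigma_0$, the divisor is therefore that of $a_{n_+}u_{n_+}$ and that of $a_{n_-}u_{n_-}$. There $(\deg_f-\deg_e)(M'_\sigma)$ equals $n_+$ and $n_-$ respectively. Hence $\mu$ is nondecreasing. Being periodic, it is constant, and so $n_+=n_-$.
\end{proof}

\subsection{The function $c$}

Let $\sigma\in[0,1[$. Take $a_+=a_0=a_-=j$ and $\BD=\FX[\sigma]\times\FX[0]\times\FX[-\sigma]$, so that $M_\BD=M_{\sigma,j}$. The Casimir relation puts the support of $\bar M_\BD$ on the following surface, on which we define a function $c$:
\begin{align}
(h-h^q)^2+(e-e^q)(f-f^q)&=0,& c&=h^2+ef,&&\text{if }\sigma=0;\label{eq:vertex}\\
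(h-h^q)^2+e^qf&=0,& c&=h,&&\text{if }\sigma\ne0.\label{eq:edge}
\end{align}
If $\sigma=0$, then $\GL_2(\mathbb F_q)$ acts by conjugation on $m=\left(\begin{smallmatrix}h&f\\e&-h\end{smallmatrix}\right)$, and $c=-\det m$. Let $m^{(q)}$ be the Frobenius image of $m$. Equation (\ref{eq:vertex}) says that $\det(m-m^{(q)})=0$, or
\begin{equation}\label{eq:polar}c+c^q=2h^{q+1}+ef^q+e^qf.\end{equation}
The right side is the polar form of $c$ at $(m,m^{(q)})$.

\begin{prop}\label{prop:c}
The function $c$ takes finitely many values on the support of $\bar M_\BD$.
\end{prop}
\begin{proof}
Otherwise the support contains an irreducible curve on which $c$ is not constant. Choose a place $\nu$ of this curve at which $c=1$.

Suppose first that $\sigma=0$. We are free to conjugate the presentation by $\GL_2(\CO_F)$. We claim that we can arrange the following: $h(\nu)=\pm1$, the function $e$ has a zero or a pole at $\nu$, and $f(\nu)$ is finite and not in $\mathbb F_q^\times$.

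If $m$ is finite at $\nu$, then $m(\nu)$ and $m(\nu)^{(q)}$ have eigenvalues $\pm1$, and their difference has determinant $0$. So they share an eigenline with the same eigenvalue, and this line is rational. After conjugation, $e(\nu)=0$ and $h(\nu)=\pm1$. If $f(\nu)\in\mathbb F_q$, we conjugate $m(\nu)$ to a diagonal matrix.

If $m$ has a pole, its leading coefficient is isotropic for $c$. By (\ref{eq:polar}) it is orthogonal to its Frobenius image, so it spans a rational line. After conjugation, $\nu(e)<\min(0,\nu(h),\nu(f))$. Substitute $f=(c-h^2)/e$ in (\ref{eq:polar}). If $h$ had a pole, the term $e^{q-1}(c-h^2)$ would have a strictly larger pole than the others. So $h$ is finite, and then this term is finite too. Hence $h(\nu)^2=1$ and $f(\nu)=0$. This proves the claim.

If $h$ were constant, then by (\ref{eq:vertex}) one of $e,f$ would be a constant in $\mathbb F_q$. It would be zero by the claim, and $c$ would be constant. So for every $\sigma$ the function $h$ is not constant, $h_0=h(\nu)$ is $\pm1$, and $e,f$ are nonzero functions.

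Center $\BD$ at $(0,h_0,0)$. The torsion point $h_0$ is a character $\chi$ as above. Put $w=-(\nu(e),\nu(h-h_0),\nu(f))$. By Lemma \ref{lem:special}, the support of $\bar M_{\BD(\eta w)}$ contains the point formed by the leading coefficients of $e$, $h-h_0$ and $f$. It also contains the orbit of this point under scaling with weights $w$, and the middle coordinate is not constant on this orbit. So $\sh-\alpha$ is not surjective on $M_{\BD(\eta w)}$ for generic $\alpha$ of norm $\|\sh\|$.

On the other hand, passing from $\BD$ to $\BD(\eta w)$ lowers the three levels by $\eta$ times the valuations of the reductions of $\se,\sh,\sff$. By (\ref{eq:vertex}) or (\ref{eq:edge}), the new level $\ell$ of $\sh$ is the mean of the other two. Thus $M_{\BD(\eta w)}=M^\chi_{\sigma'}$ for some $\sigma'$. This contradicts Proposition \ref{prop:tube}.
\end{proof}

For each direction $i$ at the point $\sigma$ of $\CT$, let $f_i$ be the normalized Fourier coordinate of $\sff$ for an apartment in which $i$ is the positive direction. The product of their reductions vanishes where $c=0$. For $\sigma\ne0$ this product is $ef$. For $\sigma=0$, equation (\ref{eq:polar}) shows that $c=0$ is the union of the rational nilpotent lines. Write $c$ also for the obvious lift of $c$ to $A_\BD$. The Nullstellensatz now gives the following.

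\begin{cor}\label{cor:rel}
The generators $m_a$ of $M_\BD$ satisfy relations
$$\Phi(c)\Big(\prod_if_i\Big)^nm_a=\sum_b\beta_{ab}m_b,$$
where $\Phi\in\CO_K[Y]$, $\Phi(0)$ is a unit, and the $\beta_{ab}$ are overconvergent of norm $<1$.
\end{cor}

\subsection{Separation by depth}\label{ss:split}

Fix a vertex $v$. Let $H$ be its congruence subgroup of level $j-20$, and let $A$ be the algebra attached to $W(v,j+4)$. All conditions $W(y,r)$ below have $d(y,v)\le6$ and $|r-j|\le4$. Each consists of three bounds on Fourier coordinates that lie in $A$, and these bounds exceed a constant $\alpha_0$ independent of $j$. So Lemma \ref{lem:loc} applies for large $j$.

\begin{lem}\label{lem:gap}
There are $\theta\in\,]0,1[$ and a grid with the following property. Suppose that a nonzero piece of $M_{v,j+4}$, for any finer grid, satisfies $W(y,r)$ with $r<j$ and $d(y,v)\le3$. Then it satisfies $W(y',j-\theta)$ for some $y'$ with $d(y',v)\le4$.
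\end{lem}
\begin{proof}
By compactness it is enough to treat all $y$ near a fixed $y_0$. Apply Corollary \ref{cor:rel} at $y_0$. Choose $\theta_0$ so small that $\|\beta_{ab}\|<q^{-n(q+1)\theta_0}$ on the polydisc of $W(y_0,j+\theta_0)$. Divide each $f_i$ at $q^{-\theta_0}$, and let $d(y,y_0)\le\theta_0/2$.

We may localize the algebra of the piece at conditions that the piece satisfies. Then $W(y,r)$ gives $\|c\|<1$, so $\Phi(c)$ is invertible. For small $\theta_0$ this holds for every apartment through $y_0$, by Lemma \ref{lem:star}.

If $\|f_i^{-1}\|\le q^{\theta_0}$ for all $i$, Corollary \ref{cor:rel} shows that the piece is zero. So $\|f_i\|\le q^{-\theta_0}$ for some $i$. Let $\sigma$ be the position of $y_0$ in the corresponding apartment. Then $\sff$ has level $\le j-\sigma-\theta_0$ and $\se$ has level $\le j+\sigma+\theta_0/2$. From $\|c\|<1$ we get $\|h^2\|<1$, so $\sh$ has level $<j$. The Casimir relation then gives level $\le j-\theta_0/5$. Hence $W(\sigma+3\theta_0/4,j-\theta_0/5)$ holds.
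\end{proof}

Let $\CT'$ be a finite subtree of a subdivision of $\CT$. Let $C^\bullet(\CT',\FN,r)$ be the cochain complex with coefficient $\FN_{W(y,r)}$ at a vertex $y$ and $\FN_{W(y,r)\wedge W(y',r)}$ at an edge $[y,y']$.

\begin{lem}\label{lem:collapse}
Suppose that, for some grid, each nonzero piece of $\FN$ satisfies $W(y,r)$ for some vertex $y$ of $\CT'$. Then $\FN\to C^\bullet(\CT',\FN,r)$ is a quasi-isomorphism.
\end{lem}
\begin{proof}
By Lemma \ref{lem:loc} we may assume that $\FN$ itself satisfies $W(y,r)$. By (W1) and (W2), the coefficient at each edge is then equal to the coefficient at its endpoint farther from $y$. These terms cancel, and $\FN_{W(y,r)}=\FN$ remains.
\end{proof}

Choose $r=r_j\in\,]j-\theta,j[$. Subdivide the edges of $\CT$ into equal parts of length less than $r-j+\theta$. Let $\CT_v$ be the subdivided ball of radius $3$ around $v$.

\begin{prop}\label{prop:split}
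There is a decomposition $M_{v,r+3}=M^{\low}\oplus M^{\high}$ such that $M^{\high}_{W(y,r)}=0$ for all vertices $y$ of the subdivision, and $M^{\low}=H^0(C^\bullet(\CT_v,M,r))$. There is no nonzero continuous $\mathscr D(H)$-linear map between the two summands, even after imposing further conditions $W$.
\end{prop}
\begin{proof}
Take $r'\in\,]r,j[$. Refine the grid so that it contains the bounds of $W(y,r)$ and $W(y,r')$ for all vertices $y$ of $\CT_v$. Call a nonzero piece {\it low} if it satisfies one of these $W(y,r)$, and {\it high} otherwise.

A nonzero face of a low piece is low. Conversely, a piece with a low face satisfies some $W(y,r')$. By Lemma \ref{lem:gap} and (W1), it satisfies $W(y'',r)$ for a vertex $y''$ of the subdivision. By (W2) we may take $y''\in\CT_v$, so the piece is low. Hence the \v Cech complex is the direct sum of its low part and its high part.

Imposing $W(y,r)$ on a high piece gives zero, since it cannot give a low face. By (W2) the same holds for $y$ outside $\CT_v$. The description of $M^{\low}$ now follows from Lemma \ref{lem:collapse}. Finally, a map between the summands induces zero on each piece, so it is zero.
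\end{proof}

After imposing any $W$, the high summand is the kernel of the map to $\prod_yM_{W\wedge W(y,r)}$, and the low summand is its unique complement. So the decomposition is canonical. It is invariant under the stabilizer of $v$, and two adjacent vertices induce the same decomposition on a common localization.

\begin{prop}\label{prop:high}
For all large $j$ we have $M^{\high}=0$.
\end{prop}
\begin{proof}
Consider $G$-equivariant families of idempotents $\varepsilon_v$ of the modules $M_{v,r_j+3}$ that kill $M^{\high}$ and that agree on the common localization of adjacent vertices. The projectors onto $M^{\low}$ form such a family, and it is nonzero for large $j$.

We lift such a family from $j$ to $j+1$. Since $r_{j+1}\le r_j+2$, it acts on every term of the complex $C^\bullet(\CT_v,M,r_{j+1})$, formed with the subdivision for $j+1$. So it acts on the low summand of $M_{v,r_{j+1}+3}$. Extend it by zero on the high summand.

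On any localization, the resulting endomorphism is characterized by three properties. It kills the high summand for $j+1$, it preserves the low one, and it induces $\varepsilon$ after imposing any $W(y,r_{j+1})$. Hence the new idempotents agree at adjacent vertices. They also lift the old ones, because the high summand for $j+1$ is contained in that for $j$.

In the limit we obtain a nonzero idempotent in $\End_G(M)=K$. It is the identity, and so $M^{\high}=0$.
\end{proof}

For a vertex or an edge $\varsigma$ of $\CT$, let $M_{\varsigma,n}$ be obtained by imposing $W(v,n)$ for the vertices $v$ of $\varsigma$. It is defined over $L$, as the base change of $\Pi^*$ to a completed enveloping algebra. Let $\Pi_{\varsigma,n}\subset\Pi$ be the dual of this Banach space over $L$. Then $\Pi=\varinjlim_n\Pi_{\varsigma,n}$.

\medskip\noindent{\it Proof of Theorem \ref{thm:res}.}
Let $\CT(\varsigma)$ be the subtree of points at distance at most $1$ from every vertex of $\varsigma$. Apply Proposition \ref{prop:high} with $j=n-1$. By (W1), each nonzero piece of $M_{\varsigma,n+1}$ satisfies $W(v',n)$ for a vertex $v'$ of $\CT$. By (W2) we may take $v'\in\CT(\varsigma)$.

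Now apply Lemma \ref{lem:collapse}, descend to $L$ and dualize. We find that $\Pi_{\varsigma,n+1}$ is resolved by the chain complex of $\CT(\varsigma)$ with coefficients $\Pi_{\bullet,n}$. The relation $\varsigma'\subset\CT(\varsigma)$ is symmetric, and each $\CT(\varsigma')$ is contractible. The double complex indexed by such pairs therefore shows that
$$C_\bullet(\CT,\Pi_{\bullet,n})\to C_\bullet(\CT,\Pi_{\bullet,n+1})$$
is a quasi-isomorphism for all large $n$. The colimit of these complexes is $C_\bullet(\CT)\otimes\Pi$, which is a resolution of $\Pi$. \qed

\section{Kirillov modules}\label{sec:kir}

From now on $p$ is arbitrary.

\subsection{Atomic objects}\label{ss:atomic}

We use the Gelfand stacks of \cite{ABLRS}, over $L$ or $C$, and their derived categories $\DD(-)$ of solid quasi-coherent sheaves. We need the following facts.
\begin{itemize}
\item[(S1)] These categories have six operations, with base change, the projection formula, and excision for open and closed subsets of Berkovich spaces. On an affinoid, dualizable objects are perfect complexes \cite[\S1.1]{ABLRS}.
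\item[(S2)] If $f$ is {\it prim} (for instance affinoid, or cohomologically proper), then $f_*$ is a twist of $f_!$. If $f$ is cohomologically smooth, which we shorten to {\it smooth}, then $f^!$ is a twist of $f^*$. Both properties are local on the target and stable under composition and base change \cite{HM}.
\item[(S3)] For a locally $F$-analytic group $H$, the category $\DD(BH^\la)$ is the derived category of solid locally analytic representations. If $H$ is compact, $BH^\la$ is prim \cite{RJRC}.
\end{itemize}
We write $H^\sm$ for the group with locally constant functions, $H^\an$ for the rigid analytic group, and $H^\dagger$ for the germ at the identity.

Let $Y$ be a stack over an affinoid $S$. Call $\CF\in\DD(Y)$ {\it atomic} over $S$ if $R\Hom(\CF,-):\DD(Y)\to\DD(S)$ commutes with colimits and with tensor products by objects of $\DD(S)$. By adjunction, atomic objects are preserved by $f^*$ for $f$ prim, by $f_!$ for $f$ smooth, and by base change in $S$. If $\jmath$ is an open immersion and $\jmath_!\CF$ is atomic, so is $\CF$. If $Y$ is affinoid, then $\DD(Y)$ is generated by pullbacks from $S$. So an atomic object on $Y$ is dualizable, hence perfect.

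The next lemma is close to \cite[Theorem 4.10]{LSW}.

\begin{lem}\label{lem:atomic}
A representation as in Theorem \ref{thm:res} is atomic.
\end{lem}
\begin{proof}
Let $G_\varsigma$ be the stabilizer of $\varsigma$. The map $M_{\varsigma,n+1}\to M_{\varsigma,n}$ is compact, so it is given by an invariant element of $M_{\varsigma,n}\otimes\Pi_{\varsigma,n+1}$. Hence
$$R\Hom_{G_\varsigma}(\Pi_{\varsigma,n+1},-)\to R\Hom_{G_\varsigma}(\Pi_{\varsigma,n},-)$$
factors through $\RG(G_\varsigma^\la,M_{\varsigma,n}\otimes-)$. This functor commutes with colimits and tensor products, as $G_\varsigma/\pi^\BZ$ is compact.

Fix a colimit or a tensor product. The cone of the comparison map for $R\Hom_G(\CF,-)$ is an exact functor of $\CF$. It kills the transition map on each of the two terms of the resolution. So it kills the composite of two transition maps on the whole resolution, and this composite is the identity of $\Pi$.
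\end{proof}

\subsection{The Fourier transform}\label{ss:fourier}

Let $\kappa$ be the universal character, viewed as a line bundle on $BN^\la\times\hN$.

\begin{prop}\label{prop:fourier}
The functor $\Delta\mapsto\RG_c(\hN,\Delta\otimes\kappa)[1]$ is an equivalence $\DD(\hN/F^{\times,\la})\to\DD(BP^\la)$, also after any base change. Up to a shift and a twist by a fixed character, its inverse is $V\mapsto\RG_c(BN^\la,V\otimes\kappa^{-1})$.
\end{prop}
\begin{proof}
The two composites are convolutions with $\RG_c(\hN,\kappa)$ and $\RG_c(BN^\la,\kappa)$. By Serre duality on $\FX$ and \cite{ST1}, $H^1_c(\FX,\CO)$ is the space of locally analytic functions on $\CO_F$. Passing to the limit, the first kernel is the compactly supported regular representation of $N$, in degree $1$.

The second kernel is obtained from $[\CO\xrightarrow{t}\CO]$ by taking smooth $N$-coinvariants. The zero locus of $t$ is the group of smooth characters, and the coinvariants select the trivial character. So both kernels are units for convolution, up to a shift and a character of $F^\times$.
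\end{proof}

Put $X=(\hN\setminus0)/F^{\times,\la}$, and let $U\subset X$ be the locus $t\ne0$. By an {\it annulus} in $\hN\setminus0$ we mean the preimage of a closed annulus at a finite level of the tower. Its ring of functions is a union of affinoid algebras with flat transition maps.

The group $\pi^\BZ$ acts properly and cocompactly on $\hN\setminus0$. So a finitely presented sheaf on $X$ descends, together with its group action, to a neighborhood of the boundary of $\FX$. Hence vector bundles on $X$ are the $\CO_F$-analytic $(\varphi_q,\Gamma)$-modules over the Robba ring of $\FX$. Over $C$ this ring is $\SR_C$. Over $L$, these modules are equivalent to the $\CO_F$-analytic modules over $\SR_L$ by \cite[Theorem A]{BSX}. (That theorem is proved by descent from $C$, which does not use the standing assumption there that $F/\BQ_p$ is Galois.)

In the same way, perfect complexes on $X$ or $X\times X$ have coherent cohomology sheaves. These are locally free on $U$ or $U\times U$, where the Lie algebra provides a connection.

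For $V\in\DD(BN^\la)$ put $J(V)=\RG_c(N^\an/N^\la,V)$. The space $H^1_c(N^\an,\CO)$ is the ring of germs of functions of $t$ at $0$, and $n\in N$ acts on it by $\exp(nt)$. So, up to a shift, $J(V)$ is the stalk at $0\in\hN$ of the Fourier transform of $V$.

\begin{lem}\label{lem:J}
If $\Pi$ is supercuspidal, then $J(\Pi)=0$.
\end{lem}
\begin{proof}
By Baire's theorem and the open mapping theorem, applied to the Banach subspaces of $\Pi$, the Jacquet modules also vanish as solid spaces.

Let $\mathfrak n\cong\CO(-2)$ be the bundle of nilpotent radicals on $\BP^1$. Consider the equivariant complex
$$\mathcal K=[\,\mathfrak n\otimes\CO(1)\otimes\Pi\to\CO(1)\otimes\Pi\,].$$
Then $\RG(\BP^1,\mathcal K)=\Pi\otimes L^2$. This has zero $N$-homology, and its image under $J$ is $J(\Pi)\otimes L^2$.

The stalk of $\mathcal K$ at the point fixed by $B$ is induced, from $B^\dagger$ to $G^\dagger$, from a twist of the $\se$-homology of $\Pi$. The group $N^\la$ acts on this stalk through $N^\an\times N^\sm$: the first factor acts by conjugation on $G^\dagger$, and the second on the $\se$-homology. The action of $N^\an$ becomes trivial after pullback to $N^\an/N^\la$. So $J$ of the stalk is a shift of its $N^\sm$-coinvariants, and these vanish by hypothesis. The $N$-homology of the stalk then vanishes too.

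By excision, $\RG_c(\BA^1,\mathcal K)$ has zero $N$-homology. Since $\BA^1=N^\an$, a change of variables identifies $J(\RG_c(\BA^1,\mathcal K))$ with the tensor product of this homology and $\RG_c(N^\an,\CO)$. So $J$ kills both parts of $\RG(\BP^1,\mathcal K)$.
\end{proof}

\subsection{The module $D$}

\begin{prop}\label{prop:perfect}
Let $V\in\DD(BG^\la\times S)$ be atomic over $S$. Suppose that $J(V)=0$ and that the central element $\pi$ acts by a scalar. Then the Fourier transform of $V|_P$ is the extension by zero of a perfect complex $\Delta(V)$ on $X\times S$.
\end{prop}
\begin{proof}
Since $G/P\pi^\BZ$ is compact, $V$ is atomic for $P\times\pi^\BZ$. The restriction $V|_P$ is a direct summand of a twisted $\pi^\BZ$-homology of $V$, so it is atomic too. Its Fourier transform has zero stalk at $0$. So it is the extension by zero of an atomic object on $X\times S$. For an annulus $Z$ the map $Z\to X$ is prim, because $F^\times$ acts properly. So the pullback to the affinoid $Z\times S$ is atomic, hence perfect.
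\end{proof}

Let $\Pi$ be as in Theorem \ref{thm:rank}, and put $D=H^0(\Delta(\Pi))$. The compactly supported cohomology on $\hN\setminus0$ of a nonzero torsion sheaf is nonzero and lies in degree $0$. For a nonzero vector bundle $\mathcal E$ it lies in degree $1$, and it contains $H^0_c(t^{-1}\mathcal E/\mathcal E)\ne0$. Since $\Pi$ lies in degree $0$, it follows that $D$ is a vector bundle, that $H^1(\Delta(\Pi))$ is torsion, and that the other cohomology sheaves vanish. The operator $\se$ is multiplication by $t$, which is surjective on $\Kir(D)$. Therefore
\begin{equation}\label{eq:kir}\se^k\Pi=\Kir(D)\qquad\text{for all large }k.\end{equation}

\begin{lem}\label{lem:norank1}
The module $D_C$ has no submodule of rank $1$.
\end{lem}
\begin{proof}
First we descend such a submodule. The corresponding isotypic part of the socle of $D_C[1/t]$ is stable under an open subgroup of $G_L$. By the Ax--Sen--Tate theorem, applied to its Pl\"ucker coordinates, it is defined over a finite extension of $L$. Its endomorphism algebra is a form of a matrix algebra. So after enlarging $L$, the module $D$ has a submodule of rank $1$. This submodule is of the form $\SR_L(\delta)$ by \cite[Proposition 1.9]{FX}.

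Let $\Sigma$ be the set of $\delta$ with $\Hom(\SR_L(\delta),D)\ne0$. Since $\pi^\BZ$ acts properly and cocompactly,
$$\Hom_{F^\times}(\delta,\Pi)=H^0(X,\Delta(\Pi)\otimes\delta^{-1})=\Hom(\SR_L(\delta),D).$$
The Weyl element therefore shows that $\Sigma$ is stable under $\delta\mapsto\omega_\Pi\delta^{-1}$. Multiplication by $t$ shows that it is stable under $\delta\mapsto x\delta$, where $x$ is the inclusion $F^\times\to L^\times$. Hence it is stable under $\delta\mapsto x^{-1}\delta$. But the spaces $\Hom(\SR_L(x^{-k}\delta),D)=\Hom(\SR_L(\delta),t^kD)$ have finite dimension and decrease to $0$. So $\Sigma$ is empty.
\end{proof}

\subsection{Morphisms}

Suppose in addition that $\Pi$ has an infinitesimal character and that $\Pi=\Kir(D)$. The operator $\sff\se=-P_\Pi(\nabla+1)$ kills $\Pi^{\se=0}=H^0_c(t^{-1}D/D)$. Hence
\begin{equation}\label{eq:sen}P_\Pi(\nabla)D\subset tD.\end{equation}
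So $-t^{-1}P_\Pi(\nabla)$ acts on $D$ and on $\Pi$. It agrees with $\sff$ on $\se\Pi=\Pi$.

\begin{prop}\label{prop:ff}
Let $\Pi_1=\Kir(D_1)$ and $\Pi_2=\Kir(D_2)$ be two such representations, with the same central and infinitesimal characters. Suppose that $\Pi_2$ has no nonzero $\fg$-finite vector. Then, over $C$,
$$\Hom_G(\Pi_1,\Pi_2)=\Hom(D_1[1/t],D_2[1/t]).$$
\end{prop}
\begin{proof}
By Proposition \ref{prop:fourier} the left side injects into the right side. Let $\phi$ belong to the right side. The torsion sheaf $(D_2+\phi D_1)/D_2$ is stable under $t$, $\nabla$ and $t^{-1}P_\Pi(\nabla)$. Its sections with compact support are $\fg$-finite vectors of $\Pi_2$, so it is zero. Thus $\phi$ induces a map $\Pi_1\to\Pi_2$ that commutes with $\fg$ and $B$.

For $v\in\Pi_1$, the function $g\mapsto g^{-1}\phi(gv)$ is locally constant on $B\backslash G$. Subtracting its value at $1$ gives a $P$-equivariant map $\phi':\Pi_1\to C_c^\infty(N)\otimes\Pi_2$. We must show that $\phi'=0$. For a smooth character $\psi$ of $N$, let $\phi_\psi:\Pi_1\to\Pi_2$ be the Fourier coefficient of $\phi'$ at $\psi$.

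As a representation of $N$, the space $C^\infty_c(N)$ is a direct sum, indexed by a partition of the set of $\psi$ into compact open subsets. On an annulus $Z$ the sheaf $D_1$ is finitely generated. So only finitely many components of the Fourier transform of $\phi'$ are nonzero on $Z$. Hence, for $\psi$ of large conductor, $\phi_\psi$ kills the classes supported in the interior of $Z$.

These classes are dense in $\Pi_1$. Indeed, by Serre duality a continuous linear form gives a section of a vector bundle on every open annulus at finite level, and the identity principle applies. So $\phi_\psi=0$ for $\psi$ of large conductor. Conjugating by the diagonal torus, we get $\phi_\psi=0$ for all $\psi\ne1$. Hence $\phi'=0$.
\end{proof}

\section{Hecke operators}\label{sec:hecke}

We now work over $C$.

\subsection{The stack $\CB$}

A perfectoid space over $C$ has a Fargues--Fontaine curve for $F$, with a marked divisor $\infty$ of degree $1$. Let $\mathrm{Bun}$ be the stack of bundles of rank $2$ and $\mathrm{Div}$ the sheaf of divisors of degree $1$. We use the classification of bundles and the basic facts on their cohomology in \cite[II, III]{FS}. In particular $H^0(\CO(\infty))$ is the universal cover $\tX$ of $\FX$, evaluation at $\infty$ is $t$, and $\mathrm{Div}=(\tX\setminus0)/F^\times$. For $x\in\mathrm{Div}$, the affine line $\BA^1_x=H^0(\CO_x)$ over the corresponding untilt is locally a quotient $\tX/F$.

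Let $Y^\dR$ be the analytic de Rham stack of $Y$, relative to $C$. We use the following results of \cite[\S\S1.2--1.4]{ABLRS}.
\begin{itemize}
\item[(R1)] The functor $Y\mapsto Y^\dR$ commutes with limits and colimits. It sends a locally profinite group $H$ to $H^\sm$. For a smooth partially proper rigid space, $Y^\dR$ is the quotient of $Y$ by the germ of the diagonal.
\item[(R2)] Morphisms that are locally quasi-pro-\'etale over a relative affine space give morphisms with a functor $f_!$. If they are also proper, they give cohomologically proper morphisms.
\item[(R3)] A smooth morphism of rigid spaces gives a smooth morphism of Hyodo--Kato stacks, whose dualizing sheaf is a shifted Tate twist.
\end{itemize}
By base change, (R3) applies to the de Rham stacks of $\BA^1_x$-bundles and $\BP^1_x$-bundles. The Tate twist is then a line bundle on $\mathrm{Div}^\dR$.

\begin{lem}\label{lem:contract}
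We have $\RG_c(\tX^\dR,\CO)=C[-2]$, and translations act trivially on it. Hence $f_!\CO$ is invertible if $f$ is the de Rham stack of an $\BA^1_x$-torsor. Moreover $\RG_c(B\tX^\dR,-)$ is conservative.
\end{lem}
\begin{proof}
We have $\tX^\dR=\hN/\Ga^\dagger$. On $H^1_c(\hN,\CO)$, the compactly supported locally analytic functions on $N$, the differential is multiplication by the coordinate. It is injective, and its cokernel is evaluation at $0$. Translations multiply by characters, so they act trivially on the cokernel. The second assertion follows by taking $F$-coinvariants. For the last one, let $i$ be the base point. Then $i_!\CO=\CO[-2]$, and the projection formula gives $i^*\CF=\RG_c(B\tX^\dR,\CF)[-2]$.
\end{proof}

Suppose that $Y$ classifies diagrams of vector bundles on the curve. Restriction to $\infty$ maps $Y$ to the analytic stack $Y_\infty$ of diagrams of vector spaces of the same shape. Put
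$$Y^\la=Y^\dR\times_{Y_\infty^\dR}Y_\infty .$$
For example $\tX^\la=\hN$, and $\mathrm{Div}^\la=X$ with $\mathrm{Div}_\infty=\BA^1/\mathbb G_m$. Put $\CB=\mathrm{Bun}^\la$, with $\mathrm{Bun}_\infty=BG^\an$. It is the quotient by $G^\an$ of the de Rham stack of bundles with a frame at $\infty$. The trivial bundle gives an open immersion $\jmath:BG^\la\to\CB$.

Let $\mathrm{Hk}$ classify inclusions $E'\subset E$ of colength $1$, with $\mathrm{Hk}_\infty=G^\an\backslash M_2^\an/G^\an$. Let $x$ be the divisor of the determinant. Let $p_1,p_2:\mathrm{Hk}^\la\to\CB\times X$ send an inclusion to $(E',x)$ and $(E,x)$.

\begin{lem}\label{lem:hecke}
The morphisms $p_1$ and $p_2$ are smooth and prim.
\end{lem}
\begin{proof}
By duality it suffices to treat $p_2$. Locally on the target, choose a basis $e_1,e_2$ of $E$ along $x+\infty$ and an equation $\xi$ of $x$. The fiber of $\mathrm{Hk}$ is $\BP^1_x$. It is covered by two charts of the form $E'=\langle e_1+be_2,\xi e_2\rangle$, with $b\in\BA^1_x$. The corresponding chart in the fiber of $\mathrm{Hk}_\infty$ is $\mathcal Q=\BA^1/\Ga$, where $n\in\Ga$ acts by translation by $\xi(\infty)n$. So, over the base, $\mathrm{Hk}^\la$ has charts $\BA_x^{1,\dR}\times_{\mathcal Q^\dR}\mathcal Q$.

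The pullback of $\BA^1_x\to\mathcal Q$ to $\BA^1$ is $H^0(\CO_{x+\infty})\to H^0(\CO_\infty)$, which is an $\BA^1_x$-torsor. By (R3) the chart is smooth over $\mathcal Q$, and $\mathcal Q$ is smooth over the base.

The map $\mathcal Q\to\mathcal Q^\dR$ has fibers $\Ga^\dagger/\Ga^\dagger$. It is prim, because $\Ga^\dagger$ is affinoid and $B\Ga^\dagger$ is prim \cite{RC}. So $\mathrm{Hk}^\la$ is prim over $\BP_x^{1,\dR}$, which is prim over the base by (R2).
\end{proof}

For $\CF\in\DD(\CB)$ put $T\CF=p_{2!}p_1^*(\CF\boxtimes\CO_X)\in\DD(\CB\times X)$. We write $T_x$ in order to name the variable in $X$. By Lemma \ref{lem:hecke}, if $\CF$ is atomic then $T\CF$ is atomic over every affinoid $S\to X$. Let $Z_x$ be the pullback along $E\mapsto E(-x)$.

Fix a point $u\in\hN(C)$ with $t(u)\ne0$, and put $T'=T_uZ_u^{-1}$. Over $U$, both $p_i$ are de Rham stacks of $\BP^1_x$-bundles. So $T'[2]$ is right adjoint to $T_u$, by (R3). The counit
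\begin{equation}\label{eq:counit}T_uT'\CF[2]\to\CF\end{equation}
becomes split surjective after applying $T'$, and hence after applying $T_u$.

\subsection{Constant terms}

For line bundles $L_1,L_2$ framed at $\infty$, let $\CY(L_1,L_2)$ classify extensions of $L_2$ by $L_1$ with a splitting at $\infty$. It is the stack of torsors under $L_1L_2^{-1}(-\infty)$, and its de Rham stack maps to $\CB$. For $\CF$ supported on bundles of degree $\deg L_1+\deg L_2$, put
$$\CTe_d(\CF)=\RG_c(\CY(L_1,L_2)^\dR,\CF),\qquad d=\deg L_1-\deg L_2 .$$
If this vanishes, it also vanishes for all families of such line bundles and all families of changes of frame. Indeed, line bundles are locally of the form $\CO(n)$, the sheaf $\CF$ is $G^\an$-equivariant, and $G^\an\to G^{\an,\dR}$ is an epimorphism. Since $\CY(\CO,\CO)^\dR=N^\an/N^\la$, we have $\CTe_0(\CF)=J(\jmath^*\CF)$ in degree $0$.

\begin{lem}\label{lem:ct1}
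If $\CTe_{d-1}(\CF)=\CTe_{d+1}(\CF)=0$, then $\CTe_d(T\CF)=0$.
\end{lem}
\begin{proof}
Let $\mathcal Z$ classify $E\in\CY(L_1,L_2)$, an inclusion $E'\subset E$, and a frame of $E'$. It maps to $\mathrm{Div}\times M_2^\an$. The pullback of $\mathrm{Hk}^\la$ to $\CY(L_1,L_2)^\dR$ is the quotient of $\mathcal Z^\dR\times_{M_2^{\an,\dR}}M_2^\an$ by $G^\an$. By base change it is enough to show that $\CF$ has zero direct image with compact support on $(\mathrm{Div}\times M_2^\an)^\dR$. We check this on two strata, after choosing local frames of the line bundles.

Where $L_1\subset E'$, the bundle $E'$ is the pullback of $E$ along $L_2(-x)\to L_2$, and it inherits a splitting at $\infty$. Its frame is then given by some $g\in G^\an$, and the matrix in $M_2^\an$ depends only on $(x,g)$. The fiber over $(x,g)$ is $\CY(L_1,L_2)$, which is an $\BA^1_x$-torsor over $\CY(L_1,L_2(-x))$. By Lemma \ref{lem:contract} we obtain a twist of $\CTe_{d+1}(\CF)$.

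On the complement, $E$ is the pushout of $E'$ along $L_1(-x)\to L_1$. Add a splitting of $E'$ at $\infty$; this $\Ga$-torsor does not affect vanishing. The two resulting splittings of $E$ differ by some $n\in\Ga$, and the matrix depends only on $(x,g,n)$. The fiber is $\CY(L_1(-x),L_2)$, which gives $\CTe_{d-1}(\CF)$.
\end{proof}

\begin{lem}\label{lem:ct2}
If $J(\Pi)=0$, then $\CTe_d(\jmath_!\Pi)=0$ for all even $d\ge-2$.
\end{lem}
\begin{proof}
For $d>0$ the bundles are unstable, and $d=0$ is the hypothesis. Let $d=-2$. Put
$$Y=\{(g,m)\in\SL_2^\an\times\tX^2:\ t(m)\text{ is the first column of }g\}.$$
Let $Y^\circ$ be the open locus where $m_1,m_2$ are independent over $F$, that is, where $m:\CO(-1)\to\CO^2$ has no zero. The locus of trivial bundles in $\CY(\CO(-1),\CO(1))$ is $Y^\circ/\SL_2(F)$. We show that $\Pi$ has no cohomology with compact support on the de Rham stacks of $(Y\setminus Y^\circ)/\SL_2(F)$ and $Y/\SL_2(F)$.

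The first stack is the quotient of $\{m_2=0\}$ by the Borel subgroup. Left multiplication of $g$ by $N^\an$ fibers it in copies of $N^\an/N^\la$, and $J(\Pi)=0$.

For the second, push forward along the $F^2$-torsor $Y\to\SL_2^\an$. This tensors $\Pi$ with the sheaf attached to the smooth representation $C_c^\infty(F^2)$ of $F^2\rtimes\SL_2(F)$. The kernel of the integral $C_c^\infty(F^2)\to C$ is compactly induced from $F^2\rtimes N$, from a nontrivial character of the second coordinate. The associated line bundle on $\SL_2^\an$ depends only on the lower left entry of $g$. This entry is invariant under $N^\an$, so this part again vanishes.

It remains to show that $\Lambda(C)=0$, where $\Lambda(V)=\RG_c(\SL_2^\an/\SL_2(F)^\la,\Pi\otimes V)$ for smooth $V$. The same fibration shows that $\Lambda$ kills smooth principal series. There is an exact sequence $0\to C\to I\to I'\to C\to0$, where $I$ and $I'$ are principal series. So its class induces an isomorphism $\Lambda(C)\to\Lambda(C)[2]$. This class is zero, because the action on the tree shows that $\SL_2(F)$ has no smooth cohomology in degree $2$. Hence $\Lambda(C)=0$.
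\end{proof}

Let $\Pi$ be as in Theorem \ref{thm:rank}, and put $\CG=T'\jmath_!\Pi$.

\begin{prop}\label{prop:stable}
Over any affinoid $S\to X$ we have $T\CG=\jmath_!V$, where $V$ satisfies the hypotheses of Proposition \ref{prop:perfect}.
\end{prop}
\begin{proof}
The sheaf $\CG$ is supported on $\CO(-1/2)$ and $\CO\oplus\CO(-1)$. So $T\CG$ is supported on $\CO^2$ and $\CO(1)\oplus\CO(-1)$. By Lemmas \ref{lem:J}, \ref{lem:ct2} and \ref{lem:ct1}, we have $\CTe_0(T\CG)=\CTe_2(T\CG)=0$. Since $\CY(\CO(1),\CO(-1))=B\tX$, Lemma \ref{lem:contract} shows that $T\CG$ vanishes on the unstable stratum. So $T\CG=\jmath_!V$ with $J(V)=0$. By Lemma \ref{lem:hecke}, $V$ is atomic. Finally, Hecke operators commute with the central element $\pi$.
\end{proof}

\subsection{The Whittaker functional}

The extensions of $\CO$ by $\CO(\infty)$ form the stack $B\tX$, and $(B\tX)^\la=B\hN$ maps to $\CB$. Evaluation at $1\in N$ is a character of $\hN$, so it gives a line bundle $\Psi$ on $B\hN$. Put $\mathcal W(\CF)=\RG_c(B\hN,\CF\otimes\Psi^{-1})$. This makes sense because $B\hN$ is fibered over $B\Ga^\an$ with fiber $BF^\sm$.

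\begin{lem}\label{lem:whit}
For $V$ as in Proposition \ref{prop:perfect}, we have $\mathcal W(T\jmath_!V)\cong\Delta(V)$, up to a fixed shift and a twist by a fixed character.
\end{lem}
\begin{proof}
Let $E'\subset E=\CO(\infty)\oplus\CO$. If $E'$ contains $\CO(\infty)$, it is unstable and does not contribute. Otherwise $E'$ is an extension of $\CO$ by $\CO(\infty-x)$, and $E$ is its pushout. So this open locus is $X\times_{BF^{\times,\la}}BP^\la$.

A point $\tilde x\in\hN\setminus0$ above $x$ trivializes $\CO(\infty-x)$. Over it, the map to $B\hN$ is induced by $N^\la\to\hN$, $n\mapsto n\tilde x$. So $\Psi$ pulls back to $\kappa$, and we obtain the inverse transform of Proposition \ref{prop:fourier}.
\end{proof}

\section{The rank of $D$}\label{sec:rank}

\subsection{Modules in two variables}

Let $\SC$ be the category of $\CO_F$-analytic $(\varphi_q,\Gamma)$-modules over $\SR_C$ with $t$ inverted. It is the category of coherent sheaves on $X$ modulo torsion. It is Tannakian, and the fiber at $u$ is a fiber functor. Let $\FG$ be the corresponding group.

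We use a theorem of Steingart \cite{Ste}. For a family of $\CO_F$-analytic $(\varphi_q,\Gamma)$-modules over an affinoid algebra $A$ over $C$, analytic cohomology is computed by a perfect complex of $A$-modules and commutes with base change.

\begin{lem}\label{lem:kunneth}
Let $\mathcal E$ be a coherent sheaf on $X\times X$. Its fiber at $(u,u)$ carries an action of $\FG\times\FG$. The restrictions of this action to the two factors and to the diagonal correspond to the restrictions of $\mathcal E$ to $X\times u$, to $u\times X$ and to the diagonal.
\end{lem}
\begin{proof}
Passing to the double dual does not change $\mathcal E$ on $U\times U$. So we may assume that $\mathcal E$ is a vector bundle. Put $\mathcal E_u=\mathcal E|_{X\times u}$. Apply Steingart's theorem to $\mathcal E_u^\vee\otimes\mathcal E$, with the second variable in a closed annulus at finite level. The Fitting ideals of the cohomology groups are stable under $\Gamma$, so these groups are locally free where $t\ne0$.

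Hence the groups $H^0$ form a vector bundle $\mathcal H$ on $X$ whose fiber at $u$ is $\End(\mathcal E_u)$. The evaluation map $\mathcal E_u\boxtimes\mathcal H\to\mathcal E$ is surjective at $(u,u)$. Being horizontal, it is surjective on $U\times U$. Apply the same argument to its kernel. A morphism between two external products is a sum of external products of morphisms. So the fiber of $\mathcal E$ is the cokernel of a morphism of representations of $\FG\times\FG$, compatibly with the three restrictions.
\end{proof}

\begin{lem}\label{lem:mero}
An object of $\SC$ whose restriction to $U$ is trivial is trivial.
\end{lem}
\begin{proof}
We must show that an invariant basis on $U$ is meromorphic near a nontrivial smooth character $\psi\in\hN$. It is defined there at one finite level of the tower. Indeed, let $b\in N$ be large, and consider the component of a section along the function $\kappa(b)$. Choose $\gamma\in\Gamma$ such that $(\gamma-1)b$ is a fixed element on which $\psi$ is a primitive $p$-th root of unity $\zeta$. Near $\psi$, the element $\gamma$ acts on this component as $\zeta$ plus an operator of norm $<|\zeta-1|$. So the component vanishes.

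The basis is thus given by a matrix $Y(t)=\sum_{n\in\BZ}Y_nt^n$ on a punctured disc. The matrix $Y(\gamma t)Y(t)^{-1}$ is analytic in $\gamma$ on the circle $|\gamma|=1$. It is holomorphic at $t=0$ for $\gamma\in\Gamma$ near $1$, and hence for all $\gamma$. Taking the coefficient of $\gamma^n$, we see that $Y_nt^nY(t)^{-1}$ is holomorphic. Finitely many $Y_n$ have no common kernel, so $Y^{-1}$ is meromorphic. Then so is $Y$.
\end{proof}

Now put
$$\CV=\mathcal W(T_xT_y\CG)\in\DD(X\times X).$$
By Propositions \ref{prop:stable} and \ref{prop:perfect} and Lemma \ref{lem:whit}, this is a perfect complex. Let $V^n$ be the fiber of $H^n(\CV)$ at $(u,u)$.

\begin{prop}\label{prop:two}
\begin{enumerate}
\item For some $n$, the twist of $D_C[1/t]$ by a fixed character is a quotient of $V^n$, as a representation of the first factor $\FG$.
\item Each $V^n$ has an involution $\iota$ that exchanges the two factors of $\FG\times\FG$. The diagonal $\FG$ acts on $(V^n)^{\iota=-1}$ by a character $\vartheta$.
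\item If this space is nonzero, then $\vartheta\otimes\SR(\omega_\Pi)^{-1}$ restricts on $U$ to a line bundle independent of $\Pi$.
\end{enumerate}
\end{prop}
\begin{proof}
Apply $\mathcal WT_x$ to (\ref{eq:counit}). By Lemma \ref{lem:whit} we get a map from $\CV|_{X\times u}$ to a shifted twist of $\Delta(\Pi)$. It is split surjective at $x=u$. The induced maps on cohomology sheaves are horizontal, so they are surjective on $U$. This proves (a).

Modifications at distinct points commute. So $\CV$ is equivariant for the exchange of $x$ and $y$, outside the diagonal. Let $Z\subset\hN$ be a connected compact neighborhood of $u$, which is an inverse limit of closed discs. Take it so small that the connection on $H^n(\CV)$ is trivial on $Z\times Z$. In this trivialization the symmetry is locally constant outside the diagonal. For a $C$-point $u'$, the space $Z\setminus F^\times u'$ is connected. So the symmetry has one value $\iota$ at all $C$-points outside the diagonal. In particular it extends across $u$ to an isomorphism between the restrictions of $H^n(\CV)$ to $X\times u$ and $u\times X$. Thus $\iota$ is an involution of $V^n$ that exchanges the two actions.

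Over $U\times U$, consider the map from chains $E''\subset E'\subset E$ to inclusions $E''\subset E$ with divisor $x+y$. It is proper. It is an isomorphism except where $x=y$ and $E''=E(-x)$, and there it is a $\BP^1_x$-bundle. By Lemma \ref{lem:contract} and (R3) we obtain a triangle
$$\CV^\flat\to\CV\to\mathrm{diag}_*\big(\mathcal W(Z_x\CG)\otimes\mathcal L\big)[-2].$$
Here $\CV^\flat$ is defined by the inclusions $E''\subset E$, and $\mathcal L$ is the inverse Tate twist. The complex $\CV^\flat$ depends only on $x+y$. So its symmetry is defined on all of $U\times U$, and it is the identity on the stalk at $(u,u)$.

A class in $H^n$ of this stalk extends to $(Z\times Z)^\dR$ for small $Z$, since cohomology on this stack commutes with colimits by (R2). After shrinking $Z$ the extension is symmetric. Its image is a symmetric horizontal section of $H^n(\CV)$, so its value in $V^n$ is fixed by $\iota$. Therefore $V^n/(V^n)^{\iota=1}$, as a bundle on the diagonal $U$, is a subquotient of a cohomology sheaf of $\mathcal W(Z_x\CG)\otimes\mathcal L$.

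The functor $Z_xZ_u^{-1}$ twists bundles by the line bundle $\CO(u-x)$ of degree $0$. On $\jmath_!\Pi$ it is therefore the tensor product with $\SR(\omega_\Pi)$. Hence $\mathcal W(Z_x\CG)=\mathcal W(T_u\jmath_!\Pi)\otimes\SR(\omega_\Pi)$. The first factor is constant, and it is perfect by Lemma \ref{lem:whit}. So on $U$ the object $(V^n)^{\iota=-1}$ is a sum of copies of $\SR(\omega_\Pi)\otimes\mathcal L$. By Lemma \ref{lem:mero}, its tensor product with its dual is trivial in $\SC$. This proves (b) and (c).
\end{proof}

\subsection{Proofs of the theorems}

\noindent{\it Proof of Theorem \ref{thm:rank}.}
The first assertion is (\ref{eq:kir}). Take $n$ as in Proposition \ref{prop:two}(a). Let $A\boxtimes A'$ be an irreducible constituent of $V^n$. It occurs in an irreducible subquotient for the group $(\FG\times\FG)\rtimes\langle\iota\rangle$. The diagonal acts by $\vartheta$ on the part of this subquotient where $\iota=-1$.

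If $A\not\cong A'$, this part is $A\otimes A'$. By Schur's lemma $\dim\Hom(\vartheta,A\otimes A')\le1$, so $A$ and $A'$ have dimension $1$. If $A\cong A'$, this part is $\wedge^2A$ or $\mathrm{Sym}^2A$, and again it has dimension at most $1$. So there are two possibilities:
\begin{equation}\label{eq:alt}
\dim A=\dim A'=1,\qquad\text{or}\qquad A\cong A',\quad\dim A=2,\quad\wedge^2A\cong\vartheta .
\end{equation}

If $\dim A=2$, no other constituent has a factor in common with $A\boxtimes A$. By the K\"unneth formula there are then no extensions between $A\boxtimes A$ and the other constituents. So $V^n$ is a direct sum of one part for each $A$ of dimension $2$, and one part whose constituents are characters. These parts have no common constituent for the first factor. Hence the quotient $D_C[1/t]$ decomposes in the same way. Its part with constituents of rank $1$ is zero by Lemma \ref{lem:norank1}. \qed

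\medskip\noindent{\it Proof of Theorem \ref{thm:main}.}
By Theorem \ref{thm:res} and Lemma \ref{lem:atomic}, Theorem \ref{thm:rank} applies to $\Pi$.

Let $\mathfrak a_k\subset U(\fg)$ be the finite-dimensional span of the conjugates of $\se^k$. It generates an ideal of finite codimension, so it does not kill $\Pi$. The vectors killed by $\mathfrak a_k$ form a closed subrepresentation, which must be zero. Thus $\Pi$ has no nonzero $\fg$-finite vector, and the same holds over $C$. The image of $\mathfrak a_k\otimes\Pi\to\Pi$ is closed by admissibility \cite{ST2}, so it is $\Pi$.

On the other hand $\fg\,\se^{k+2}\subset\se^kU(\fg)$. So by (\ref{eq:kir}) the space $\Kir(D)$ is stable under $\fg$, and it contains $\mathfrak a_k\Pi$ for large $k$. Hence $\Pi=\Kir(D)$. We put $D(\Pi)=D$. It is unique by Proposition \ref{prop:fourier}.

By Proposition \ref{prop:ff}, the endomorphisms of $D_C[1/t]$ are scalars. So there is a single summand in Theorem \ref{thm:rank}. If its length were at least $2$, mapping an irreducible quotient onto an irreducible submodule would give a nonscalar endomorphism. So $D_C[1/t]$ is irreducible of rank $2$. This proves (a).

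The first assertion of (b) is (\ref{eq:sen}). By (\ref{eq:alt}) and Proposition \ref{prop:two}(c), the restriction of $\det D\otimes\SR(\omega_\Pi)^{-1}$ to $U$ does not depend on $\Pi$. By Lemma \ref{lem:mero} its class in $\SC$ does not depend on $\Pi$ either. This class is given by a character \cite[Proposition 1.9]{FX}.

Finally, $\omega_\Pi$ determines the sum of the roots of $P_\Pi$. By (\ref{eq:sen}), any eigenvalue of $\nabla$ on $D/t$ is one of the roots. So two representations with the same $D$ and the same central character have the same infinitesimal character. By Proposition \ref{prop:ff} they are isomorphic over $C$. Composing with a suitable linear form $C\to L$ gives a nonzero map over $L$, which is an isomorphism by irreducibility and admissibility. This proves (c). \qed

\begin{rem}
The Drinfeld tower supplies supercuspidal representations for every $F$. Let $\mathcal E$ be the equivariant bundle with connection on the Drinfeld half plane $\Omega$ attached to an irreducible smooth representation, of dimension at least $2$, of the multiplicative group of the quaternion algebra. Then $\se$ acts on $\mathcal E$ through the connection. So the Jacquet modules of $H^1_c(\Omega,\mathcal E)$ are those of the compactly supported de Rham cohomology of $\mathcal E$, and these vanish by \cite{CDN}. For the first covering, admissibility and irreducibility are treated in \cite{AW2}.
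\end{rem}

\end{document}
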